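\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Partial regularity and spiral structure of free boundaries in strongly competing Lotka--Volterra systems with weakly asymmetric coefficients}
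\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the segregated limits, as $\beta\to+\infty$, of the system
\[
-\Delta u_i=-\beta u_i^{p_i}\sum_{j\ne i}a_{ij}u_j^{p_j},\qquad 1\le i\le k,
\]
in dimension $N\ge3$, when the matrix $(a_{ij})$ is close to symmetric but need not be symmetrizable. Almgren's monotonicity formula is then unavailable, and the asymmetry does not decay under blow-up. First, for $N=3$ and asymmetry small in terms of the growth of the solution at one scale, we prove that the solution vanishes to finite order everywhere. The singular set of its free boundary is rectifiable with finite length, and at almost every singular point all blow-ups are logarithmic spirals. Next, we obtain the corresponding $(N-2)$-dimensional statements in every dimension, outside a set of arbitrarily small Hausdorff content. Finally, in every dimension and under a smallness condition independent of the solution, we show that the singular points of lowest order form a $C^{1,1/4}$ manifold of codimension two around which exactly three species spiral. The main tool is a Carleson type estimate that replaces the monotonicity formula.
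\end{abstract}

\section{Introduction}\label{sec:1}

This paper concerns the free boundaries produced by the strongly competing system
\begin{equation}\label{eq:system}
-\Delta u_{i,\beta}=-\beta u_{i,\beta}^{p_i}\sum_{j\ne i}a_{ij}u_{j,\beta}^{p_j},\qquad u_{i,\beta}>0\quad\text{in }\Omega,\qquad 1\le i\le k,
\end{equation}
where $\Omega\subset\R^N$ is a domain, $N\ge3$, $k\ge3$, $p_i\ge1$, and $A=(a_{ij})$ has positive off-diagonal entries. We write
\[
m:=N-2,\qquad q_{ij}:=\frac{a_{ij}}{a_{ji}},\qquad \eps(A):=\max_{i\ne j}|\log q_{ij}|.
\]

Uniformly bounded solutions of \eqref{eq:system} are locally uniformly Lipschitz as $\beta\to+\infty$. For arbitrary matrices and exponents this is a recent theorem of Zhang \cite{Z}, which followed \cite{CTV1,WZ,SZ}. The limits belong to the class introduced by Conti, Terracini and Verzini \cite{CTV1,CTV2}:
\[
\sS_A(\Omega):=\left\{\bu\in (H^1_{\rm loc}\cap C)(\Omega;\R^k):\
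\begin{array}{l}
u_i\ge0,\quad u_iu_j\equiv0\ \ (i\ne j),\\
-\Delta u_i\le0,\quad -\Delta\widehat u_i\ge0
\end{array}\right\},
\]
where $\widehat u_i:=u_i-\sum_{j\ne i}q_{ij}u_j$. We allow $\bu\equiv0$, and write $\sS_0$ for the class with $\eps(A)=0$.

The free boundary of $\bu$ is $\Gamma_{\bu}:=\{\bu=0\}$. A point $x\in\Gamma_{\bu}$ is \emph{regular} if only two components $u_i,u_j$ are nontrivial near $x$, and the function $u_i-q_{ij}u_j$, which is then harmonic, has nonzero gradient at $x$. Near such a point $\Gamma_{\bu}$ is an analytic hypersurface. The other points of $\Gamma_{\bu}$ form the \emph{singular set} $\Sigma_{\bu}$. This closed set contains the singular set as defined in \cite{Z}, as well as any open set on which $\bu$ vanishes.

In the symmetric case the free boundary is well understood. Elements of $\sS_0$ satisfy Almgren's monotonicity formula, have the strong unique continuation property, and have a singular set of dimension at most $N-2$ \cite{CKL,TT}. They are energy minimizing maps into a tree \cite{WZ}. Alper \cite{A} (see also \cite{D}) proved that the singular set is rectifiable with locally finite $\cH^{N-2}$ measure, using the method of Naber and Valtorta \cite{NV}. Ognibene and Velichkov \cite{OV} proved the regularity of triple junctions by an epiperimetric inequality.

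In the asymmetric case, Terracini, Verzini and Zilio \cite{TVZ} showed by two-dimensional methods that, for $N=2$ and under suitable boundary conditions, singular points are isolated and the interfaces approach them along logarithmic spirals. In particular, Almgren's formula fails and blow-ups need not be homogeneous. They asked what survives in higher dimensions. The question is raised again in \cite{Z}, where it is pointed out that the bound $\dim\Sigma_{\bu}\le N-2$ is not known. Later work on asymmetric competition treats planar rotating waves \cite{STVZ,SVZ} and one-dimensional or radial profiles \cite{LT}. We know of no earlier bound on the singular set for a non-symmetrizable matrix in dimension $N\ge3$.

Here we answer these questions for weakly asymmetric matrices. We first describe the model singularities. Write $x=(z,\xi)\in\mathbb C\times\R^m$ and $z=re^{\ii\theta}$. Let $h\ge3$, and let $(c_l)_{l\in\mathbb Z}$ be an $h$-periodic word in $\{1,\dots,k\}$ with $c_l\ne c_{l+1}$. Set
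\begin{equation}\label{eq:alpha}
e^{2\pi\alpha}=\prod_{l=0}^{h-1}q_{c_lc_{l+1}},\qquad \mu=\frac h2-\ii\alpha,\qquad \lambda_0=1,\quad \lambda_l=q_{c_lc_{l+1}}\lambda_{l+1}.
\end{equation}
On the universal cover of $\{z\ne0\}$, define
\[
U_{c_l}=\lambda_l\,|\im z^\mu|\quad\text{in the sector}\quad l\pi<\im(\mu\log z)<(l+1)\pi,
\]
the other components being zero there. By \eqref{eq:alpha}, $\bm U$ is single valued. A \emph{spiral with $h$ arms} is a positive multiple of $\bm U$ composed with an isometry, and its \emph{axis} corresponds to $\{z=0\}$. These are the profiles of \cite{TVZ}, extended trivially in $m$ directions.

Let
\[
H(x,r):=\Big(\frac1{|\partial B_r|}\int_{\partial B_r(x)}|\bu|^2\Big)^{1/2},\qquad
\cN_j(x):=\log_2\frac{H(x,2^{1-j})}{H(x,2^{-j})},
\]
with $\cN_j(x)=+\infty$ if the denominator vanishes. We call $x\in\Sigma_{\bu}$ a \emph{spiral point} if the rescalings $\bu(x+r\,\cdot)/H(x,r)$ are locally uniformly precompact as $r\to0$, and all their limits are spirals with the same axis, the same $h$ and the same $|\alpha|$. For a spiral, $H(0,r)$ is a multiple of $r^{h/2+2\alpha^2/h}$. Hence at a spiral point
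\begin{equation}\label{eq:order}
\lim_{r\to0}\frac{\log H(x,r)}{\log r}=\frac h2+\frac{2\alpha^2}{h}.
\end{equation}

Our first two theorems concern solutions $\bu\in\sS_A(B_4)$ with
\begin{equation}\label{eq:M}
0<\sup_{B_4}|\bu|\le M\sup_{B_1}|\bu|<+\infty.
\end{equation}

\begin{theorem}\label{thm:3d}
Let $N=3$, $k\ge3$ and $M\ge1$. There exist $\eps_0,C>0$, depending only on $k$ and $M$, such that if $\eps(A)\le\eps_0$ and $\bu\in\sS_A(B_4)$ satisfies \eqref{eq:M}, then:
\begin{enumerate}
\item[(1)] $0<H(x,2r)\le CH(x,r)$ for all $x\in B_1$ and $0<r\le1$. In particular, $\bu$ vanishes to bounded order in $B_1$, and $\Gamma_{\bu}\cap B_1$ has empty interior.
\item[(2)] $\Sigma_{\bu}\cap B_1$ is countably $1$-rectifiable, and $\cH^1(\Sigma_{\bu}\cap B_1)\le C$.
\item[(3)] $\cH^1$-almost every point of $\Sigma_{\bu}\cap B_1$ is a spiral point.
\end{enumerate}
\end{theorem}

In higher dimensions the same picture holds outside a set of small Hausdorff content $\cH^{N-2}_\infty$.

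\begin{theorem}\label{thm:all}
Let $N\ge3$, $k\ge3$ and $M\ge1$. There exist $\Lambda,C>0$, depending only on $N,k,M$, such that for every $\kappa>0$ there is $\eps_0>0$ with the following property. Let $\eps(A)\le\eps_0$, let $\bu\in\sS_A(B_4)$ satisfy \eqref{eq:M}, and put
\[
X:=\{x\in\Sigma_{\bu}\cap B_1:\ \cN_j(x)\le\Lambda\text{ for all }j\ge0\},\qquad Z:=(\Sigma_{\bu}\cap B_1)\setminus X.
\]
Then:
\begin{enumerate}
\item[(1)] $X$ is countably $(N-2)$-rectifiable, $\cH^{N-2}(X)\le C$, and $\cH^{N-2}$-almost every point of $X$ is a spiral point.
\item[(2)] $\cH^{N-2}_\infty(Z)\le\kappa$.
\end{enumerate}
\end{theorem}

Next we describe the singular points of lowest order. Here the smallness condition does not depend on the solution.

\begin{theorem}\label{thm:filament}
Let $N\ge3$ and $k\ge3$. There exist $\eps_0,\gamma>0$, depending only on $N$ and $k$, with the following property. Let $\eps(A)\le\eps_0$, $\bu\in\sS_A(\Omega)$ and $x_0\in\Sigma_{\bu}$, and assume that
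\[
\limsup_{r\to0}r^{-3/2-\gamma}H(x_0,r)>0.
\]
Then, in a neighborhood of $x_0$, exactly three components $u_i,u_j,u_l$ are nontrivial, and $\Sigma_{\bu}$ is an $(N-2)$-dimensional manifold of class $C^{1,1/4}$. Each of its points is a spiral point with three arms, whose axis is the tangent space of $\Sigma_{\bu}$. The vanishing order \eqref{eq:order} at these points is
\[
\frac32+\frac{1}{6\pi^2}\Big(\log\frac{a_{ij}a_{jl}a_{li}}{a_{ji}a_{lj}a_{il}}\Big)^2.
\]
\end{theorem}

For the Dirichlet problem, the growth assumption \eqref{eq:M} is automatic.

\begin{corollary}\label{cor:dirichlet}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and $K\Subset\Omega$. Let $\bm\varphi\not\equiv0$ be continuous on $\partial\Omega$, with $\varphi_i\ge0$ and $\varphi_i\varphi_j\equiv0$ for $i\ne j$. There exist $\eps_0,C>0$ such that, if $\eps(A)\le\eps_0$, every $\bu\in\sS_A(\Omega)\cap C(\overline\Omega;\R^k)$ with boundary values $\bm\varphi$ vanishes to order at most $C$ in $K$. Moreover, $\Sigma_{\bu}\cap K$ is rectifiable, has length at most $C$, and consists of spiral points up to an $\cH^1$-null set.
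\end{corollary}

\begin{remark}
(i) The exponent $N-2$ is optimal, as the spirals show.\\
(ii) Multiplying the components by constants replaces $q_{ij}$ by $q_{1i}q_{ij}q_{j1}$. So it suffices that the cyclic products $q_{ij}q_{jl}q_{li}$ be close to $1$. They need not equal $1$.\\
(iii) If $N=3$ and $\bu$ vanishes to order at most $\Lambda$ at a point, then a rescaling of $\bu$ about that point satisfies \eqref{eq:M} with $M=4^{\Lambda+1}$. Thus Theorem \ref{thm:3d} applies near every such point, with $\eps_0$ depending only on $k$ and $\Lambda$.\\
(iv) The results are perturbative. The constant $\eps_0$ comes from compactness, and we claim nothing for large asymmetry. For $N\ge4$ we do not prove that $Z$ is empty. That would follow, for a suitable $\Lambda$, if the set of degrees of homogeneous elements of $\sS_0(\R^N)$ contained no half-line; see Section \ref{sec:5}.
\end{remark}

Let us explain the difficulty. For linear equations with H\"older coefficients there is no monotonicity formula either, but the perturbation decays at small scales, and measure bounds can be recovered \cite{HJ}. Our perturbation is scale invariant. It produces an error of the same size at every scale, so compactness alone gives at best a dimension bound $N-2+o(1)$. It could also make the doubling index drift to infinity.

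We overcome the first problem by working with quantities that are unchanged when the solution is multiplied by a constant on each side of an interface. Away from $\Sigma_{\bu}$, the solution is described by a multivalued harmonic function $f$, and $t=c|\nabla f|/|D^2f|$ is a single valued substitute for the distance to the singular set. The flux of $\nabla\log t$ measures the size of that set. We bound this flux together with the deviation of $f$ from the spirals, and obtain the Carleson estimate of Proposition \ref{prop:carleson}. For the second problem, we show that the doubling index can increase only on a small set. In dimension three we exclude the drift altogether, by a Sard type theorem for the degrees of homogeneous solutions.

Several ideas are borrowed. The clean-up lemma is from \cite{CKL}. The counting of scales comes from the quantitative stratification of Cheeger and Naber \cite{CN}, and the region used in Section \ref{sec:3} is modeled on the neck regions of Jiang and Naber \cite{JN}. Gaps in the set of degrees are used to control doubling indices in \cite{HJ}. Linearization about a cylindrical model, combined with a topological exclusion of holes, goes back to Simon \cite{Si} and is used in \cite{OV}. The variation of eigenvalues with respect to branch points on $\mathbb S^2$ is studied in \cite{TW}.

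Section \ref{sec:2} contains compactness properties and the facts we need about the symmetric class. Section \ref{sec:3} is devoted to the Carleson estimate. Theorem \ref{thm:all} is proved in Section \ref{sec:4}, Theorem \ref{thm:3d} and Corollary \ref{cor:dirichlet} in Section \ref{sec:5}, and Theorem \ref{thm:filament} in Section \ref{sec:6}. The letters $c,C$ stand for positive constants whose value may change. We always assume $\eps(A)\le1$. Dyadic cubes are half open, and a cube $Q$ of generation $j$ has side $\ell(Q)=2^{-j}$.

\section{Preliminaries}\label{sec:2}

Each $u_i$ is harmonic where it is positive, and $|\bu|=\sum_iu_i$ is subharmonic. Hence $H(x,\cdot)$ is nondecreasing, and $H(x,r)$ bounds $\bu$ on compact subsets of $B_r(x)$. We write $(A_n,\bu_n)\to(A,\bv)$ if the ratios $q_{ij}$ converge and $\bu_n\to\bv$ locally uniformly.

\begin{lemma}\label{lem:compact}
If $\bu_n\in\sS_{A_n}(\Omega)$ are locally uniformly bounded, then a subsequence of $(A_n,\bu_n)$ converges to some $(A,\bv)$ with $\bv\in\sS_A(\Omega)$.
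\end{lemma}

\begin{proof}
Let $\bu\in\sS_A(\Omega)$, $\bu(x_0)=0$ and $M_j(r):=\sup_{B_r(x_0)}u_j$. Fix $s\in(0,1)$ with $(1-s)^N\ge2/3$. If $\{u_j>0\}$ fills at most half of $B_r(x_0)$, the mean value inequality gives $M_j(sr)\le\frac34M_j(r)$. At each radius this applies to all indices but one. Therefore, for every $p\ge1$, all indices but at most one satisfy $M_j(s^pr)\le(3/4)^{p/2}M_j(r)$.

For the remaining index $i$, the function $\widehat u_i$ is superharmonic and vanishes at $x_0$, so
\[
M_i(\rho/2)\le \frac{C}{\rho^N}\int_{B_\rho(x_0)}u_i\le C\sum_{j\ne i}M_j(\rho).
\]
Thus $\bu$ decays at a uniform H\"older rate at its zeros. With interior estimates for harmonic functions, this gives uniform local H\"older bounds. Caccioppoli's inequality gives local $H^1$ bounds, and the defining inequalities pass to the limit.
\end{proof}

The next lemma is a form of the Clean-Up Lemma of \cite{CKL}. We include a proof for asymmetric matrices.

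\begin{lemma}\label{lem:cleanup}
Let $(A_n,\bu_n)\to(A,\bv)$ and $x\in\Omega\setminus\Sigma_{\bv}$. There is a ball around $x$ in which, for $n$ large, $\bu_n$ has no singular point and has the same nontrivial components as $\bv$.
\end{lemma}

\begin{proof}
The case $\bv(x)\ne0$ is clear. Otherwise we may assume that $x=0$, that only $v_1,v_2$ are nontrivial in $B_2$, and that $\partial_1(v_1-q_{12}v_2)\ge2$ there. We drop the index $n$ and set
\[
f:=u_1-q_{12}u_2,\qquad \phi:=\sum_{l\ge3}u_l,\qquad r_p:=\tfrac12+2^{-p-1},\qquad M_p:=\sup_{B_{r_p}}\phi.
\]
Let $r_p':=(r_p+r_{p+1})/2$, and let $g_p$ be harmonic in $B_{r_p}$ with boundary values $f$. The function $\widehat u_1$ is superharmonic, $-q_{12}\widehat u_2$ is subharmonic, and both differ from $f$ by at most $C\phi$. Hence $|f-g_p|\le CM_p$ in $B_{r_p}$. It follows that
\begin{equation}\label{eq:grad}
|\nabla(g_{p+1}-g_p)|\le C2^pM_p\quad\text{in }B_{r'_{p+1}}.
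\end{equation}

Suppose that $\partial_1g_p\ge1$ in $B_{r'_p}$. Since $f=0$ wherever $\phi>0$, the set $\{\phi>0\}\cap B_{r'_p}$ lies in $\{|g_p|\le CM_p\}$, and so has measure at most $CM_p$. As $\phi$ is subharmonic,
\[
M_{p+1}\le C2^{Np}M_p^2.
\]
For $n$ large, $M_0$ is small and $\partial_1g_0\ge3/2$ in $B_{r_0'}$. By induction and \eqref{eq:grad}, we get $M_p\le2^{-Np}M_0$ and $\partial_1g_p\ge1$ in $B_{r'_p}$ for all $p$. Thus $\phi\equiv0$ in $B_{1/2}$. There $f$ is harmonic and converges smoothly to $v_1-q_{12}v_2$.
\end{proof}

In particular, limits of singular points are singular.

When $\eps(A)=0$, a spiral has $\alpha=0$ and straight interfaces. We then call it a \emph{cylinder of order $h$}. We use the following known facts about a nontrivial $\bv\in\sS_0(\Omega)$. See \cite{CTV2,CKL,TT} for (S1) and (S2), and \cite[Lemma 4.2]{ST} and \cite[Theorem 1.1 and Section 3]{OV} for (S3).

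\begin{enumerate}
\item[(S1)] $\bv$ is locally Lipschitz, $H(x,r)>0$, and $\log H(x,r)$ is a convex function of $\log r$. If it is affine with slope $\nu$ on an interval, then $\bv$ is $\nu$-homogeneous about $x$ in the corresponding annulus. In particular, blow-ups are homogeneous.
\item[(S2)] If $\Omega=\R^N$ and $\bv$ is homogeneous, singular at $0$ and invariant along an $m$-dimensional subspace, then $\bv$ is a cylinder.
\item[(S3)] There is $\gamma=\gamma(N)>0$ such that, if $\Omega=\R^N$ and $\bv$ is singular at $0$ and homogeneous of degree at most $\frac32+2\gamma$, then $\bv$ is a cylinder of order $3$.
\end{enumerate}

Let $\mathcal F_N\subset(0,\infty)$ be the set of positive degrees of nontrivial homogeneous elements of $\sS_0(\R^N)$.

\begin{lemma}\label{lem:doubling}
Let $\Lambda>0$, $\bu\in\sS_A(\Omega)$, $B_{2^{1-j}}(x)\Subset\Omega$ and $\cN_j(x)\le\Lambda$.
\begin{enumerate}
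\item[(1)] Given $T\in\mathbb N$ and $\eta>0$, if $\eps(A)\le\eps_0(N,k,\Lambda,T,\eta)$, then $\cN_{j+i}(x)\le\cN_j(x)+\eta$ for $1\le i\le T$.
\item[(2)] If $\Lambda\notin\mathcal F_N$ and $\eps(A)\le\eps_0(N,k,\Lambda)$, then $\cN_i(x)\le\Lambda$ for all $i\ge j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take counterexamples with $\eps(A_n)\to0$, normalized by $x=0$, $j=0$ and $H(0,1)=1$. A subsequence converges in $B_2$ to some $\bv\in\sS_0(B_2)$ with $H(0,1)=1$ and $\log_2H(0,2^-)\le\lim_n\cN_0$. The indices $\cN_i$ with $i\ge1$ converge, so the convexity in (S1) gives (1).

For (2) it suffices to treat $i=1$. If the claim fails, then $\bv$ satisfies $\cN_1(0)\ge\Lambda\ge\log_2H(0,2^-)$. By (S1), $\bv$ is $\Lambda$-homogeneous in $B_2\setminus \overline{B_{1/2}}$. Its homogeneous extension belongs to $\sS_0(\R^N)$, because a point has zero capacity. This contradicts $\Lambda\notin\mathcal F_N$.
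\end{proof}

We close this section with the multivalued function mentioned in the introduction. Every point of $\Omega\setminus\Sigma_{\bu}$ has a ball around it in which $u_i$ or $u_i-q_{ij}u_j$ is harmonic and the remaining components vanish. We call any nonzero real multiple of this function a \emph{potential}. Two potentials are proportional near a common point where $\bu\ne0$, hence on the whole intersection of their balls. So potentials can be continued along paths in $\Omega\setminus\Sigma_{\bu}$. Continuation along a loop multiplies a potential by a constant, which is $1$ if the loop is contractible in $\Omega\setminus\Sigma_{\bu}$.

\section{A Carleson type estimate}\label{sec:3}

In this section $h_0\ge3$ is fixed, and constants may depend on $N$, $k$ and $h_0$.

\subsection{Cylindrical scales and the excess}

Let $y\in\Sigma_{\bu}$ and $s>0$. We say that $(y,s)$ is \emph{$\delta$-cylindrical} if $\eps(A)\le\delta$, $B_{s/\delta}(y)\subset\Omega$, and
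\[
|c\,\bu(y+s\,\cdot)-\bm V|\le\delta\quad\text{in }B_{1/\delta}
\]
for some $c>0$ and some cylinder $\bm V$ of order $h\le h_0$, with $|\bm V|=|\im z^{h/2}|$ in suitable orthonormal coordinates. We fix one such $\bm V$ for each pair, put $\nu:=h/2$, and let $P(y,s)$ be the $m$-plane through $y$ parallel to the axis of $\bm V$. Set
\[
G_L(y,s):=\{x\in B_{Ls}(y):\ \dist(x,P(y,s))>s/L\}.
\]

Below, $o(1)$ denotes a quantity that tends to $0$ as $\delta\to0$, for each fixed value of auxiliary parameters such as $L$. Lemma \ref{lem:cleanup} and compactness give the following two properties when $\delta$ is small in terms of $L$.

\begin{enumerate}
\item[(C1)] $G_L(y,s)$ contains no singular point. On its universal cover, a suitably normalized potential $f$ is $o(1)$-close to $\im z^\nu$, with any fixed number of derivatives, over any fixed range of $\theta$. One turn around the axis multiplies $f$ by $(-1)^he^{2\pi\alpha}$, where $\alpha=o(1)$ is given by \eqref{eq:alpha} for the word of $\bm V$.
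\item[(C2)] Let $(y',s')$ also be $\delta$-cylindrical, with $1/L\le s'/s\le L$ and $|y-y'|\le Ls$. Then the two pairs have the same order, and the same word up to shift and reversal. Their planes are $o(1)s$-close in $B_{Ls}(y)$.
\end{enumerate}

A \emph{model} is a branch of
\[
F(x)=\im\,(\omega\cdot x+b)^{\nu-\ii a},\qquad \omega\in\mathbb C^N\setminus\{0\},\quad \omega\cdot\omega=0,\quad b\in\mathbb C,\quad a\in\R.
\]
Its axis is the $m$-plane $\{\omega\cdot x+b=0\}$. Models are harmonic. Their class is invariant under similarities and under multiplication by nonzero real constants. For a harmonic function $f$, put
\[
t_f:=\sqrt2\,(\nu-1)\frac{|\nabla f|}{|D^2f|},
\]
where $|D^2f|$ is the Hilbert--Schmidt norm. For a model,
\begin{equation}\label{eq:tmodel}
t_F=\frac{\nu-1}{|\nu-1-\ii a|}\,\dist(\cdot,\text{axis of }F).
\end{equation}

\begin{lemma}\label{lem:manifold}
Let $B$ be a closed ball disjoint from $\{z=0\}$, and let $F_0$ be a branch of $\im z^\nu$ on $B$. The models on $B$ that are uniformly close to $F_0$ form a smooth finite dimensional submanifold of $C(B)$, with $(\omega,b,a)$ as parameters. Its tangent space at $F_0$ is
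\[
\mathcal T=\big\{\im\big(b_0z^\nu+(b_1+b_2\cdot\xi)z^{\nu-1}\big)+b_3\re(z^\nu\log z)\big\},
\]
where $b_0,b_1\in\mathbb C$, $b_2\in\mathbb C^m$ and $b_3\in\R$.
\end{lemma}

\begin{proof}
Since $\nu>1$, the differential of $(\omega,b,a)\mapsto F$ at $((1,\ii,0),0,0)$ is injective, and its image is $\mathcal T$. It remains to show that models $F_n\to F_0$ can be written with converging parameters.

By \eqref{eq:tmodel}, $t_{F_n}^2$ is a quadratic polynomial, and it converges to $|z|^2$ inside $B$. So $a_n\to0$ and the axes converge. Write $F_n=\im(c_nz_n^{\nu-\ii a_n})$, where $z_n$ is an isometric complex coordinate normal to the axis of $F_n$. After rotating $z_n$, and if necessary replacing $(z_n,a_n,c_n)$ by $(\bar z_n,-a_n,-\bar c_n)$, we have $z_n\to z$ with converging branches. Convergence of the gradients then gives $c_n\to1$.
\end{proof}

In particular, if two models near $F_0$ differ by $\lambda$ on $B$, they differ by $O(\lambda)$ on any fixed compact subset of the universal cover of $\{z\ne0\}$.

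For $x\in G_L(y,s)$, let $f$ be a potential near $x$. We define $t(x):=t_f(x)$ and the \emph{excess}
\[
e(x):=\inf_F\ \frac{\sup_{B_{t(x)/4}(x)}|f-F|}{t(x)|\nabla f(x)|},
\]
where $F$ ranges over the models whose axis misses $\overline{B_{t(x)/2}(x)}$. Both $t$ and $e$ are single valued, and they depend only on $\bu$ and $h$. By (C1), in $G_L(y,s)$ we have
\begin{equation}\label{eq:tbasic}
t=\dist(\cdot,P(y,s))+o(1)s,\qquad |\nabla t|=1+o(1),\qquad e=o(1).
\end{equation}
By \eqref{eq:tmodel}, $\Delta\log t_F$ and $D^3(t_F^2)$ vanish for every model. Interior estimates for the harmonic function $f-F$ therefore give
\begin{equation}\label{eq:defect}
t^2|\Delta\log t|+t\,|D^3(t^2)|\le Ce,
\end{equation}
with $C$ independent of $L$. Finally, we define a shell and the mean excess on it by
\[
S(y,s):=\{x\in B_{8s}(y):\dist(x,P(y,s))>2s\},\qquad E(y,s):=s^{-N}\int_{S(y,s)}e.
\]

\subsection{A Liouville type theorem and its consequence}

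\begin{lemma}\label{lem:liouville}
Let $w$ be harmonic on the universal cover of $\{z\ne0\}$, with $w(r,\theta+2\pi,\xi)=(-1)^hw(r,\theta,\xi)$. Put
\[
e_w(x):=r^{-\nu}\inf_{\phi\in\mathcal T}\sup_{B_{r/5}(x)}|w-\phi|.
\]
If $\int_{\R^N}e_w\,r^{-3/2}(1+|x|)^{-m-1}dx<\infty$, then $w\in\mathcal T$.
\end{lemma}

\begin{proof}
Let $\mathcal D:=r\partial_r$. The operators
\[
L_0:=(\mathcal D-\nu)^2(\mathcal D-\nu+1),\qquad L_1:=r(\mathcal D-\nu+1)\nabla_\xi,\qquad L_2:=r^2D_\xi^2
\]
annihilate $\mathcal T$. So $|L_iw|\le Cr^\nu e_w$ by interior estimates. Let $w_n(r,\xi)$ be the Fourier coefficient of $e^{\ii n\theta/2}$ in $w$, where $n\ge0$ and $n\equiv h\pmod 2$. Then
\begin{equation}\label{eq:modes}
\int_0^\infty\!\!\int_{\R^m}|L_iw_n|\,r^{-\nu-1/2}(1+r+|\xi|)^{-m-1}\,d\xi\,dr<\infty,\qquad i=0,1,2.
\end{equation}

\textbf{Step 1.} Fix a ball $B\subset\R^m$. The solutions of $L_0\phi=0$ are spanned by $r^{\nu-1}$, $r^\nu$ and $r^\nu\log r$. Variation of constants from $r=1$ and \eqref{eq:modes} give, for $r\le1$,
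\begin{equation}\label{eq:near}
\|w_n(r,\cdot)\|_{L^1(B)}\le Cr^{\nu-1}\Big(1+\int_r^1\rho^{-\nu}\|L_0w_n(\rho,\cdot)\|_{L^1(B)}\,d\rho\Big)\le Cr^{\nu-1}.
\end{equation}
Regard $g:=r^{-n/2}w_n$ as a function on $\R^{n+2}\times\R^m$, with $r$ the norm of the first variable. It is harmonic for $r>0$. By \eqref{eq:near} it is locally integrable, and cutting off at radius $r$ produces an error $O(r^{n/2+\nu-1})$ in the weak formulation. Hence $g$ is harmonic in the whole space.

\textbf{Step 2.} Let $n<h-2$. Then \eqref{eq:near} gives $g(0,\xi)=0$. In the expansion $g=\sum_jr^{2j}g_j(\xi)$ we have $2j(2j+n)g_j=-\Delta g_{j-1}$. Hence $w_n\equiv0$.

\textbf{Step 3.} Let $n\ge h-2$. By \eqref{eq:modes} with $i=2$, the mean of $|D_\xi^2g|$ over the ball of radius $\rho$ in $\R^{n+2+m}$ is $O(\rho^{\nu-n/2-3/2})$. This tends to $0$ as $\rho\to\infty$, so the harmonic function $D^2_\xi g$ vanishes. Since entire radial harmonic functions are constant,
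\[
w_n=r^{n/2}(b+b'\cdot\xi)
\]
with constant $b,b'$. Convergence at infinity in \eqref{eq:modes} forces $b'=0$ if $n\ge h$ (take $i=1$), and then $b=0$ if $n\ge h+2$ (take $i=0$). The remaining modes lie in $\mathcal T$.
\end{proof}

Writing $t=t(x)$ and $t'=t(x')$, we introduce the symmetric kernel
\[
K(x,x'):=\frac{(tt')^{1/2}}{(t+t'+|x-x'|)^{m+1}}.
\]
Suppose that, at $x$ and on a set $G$, the function $t$ is within a factor $2$ of the distance to one fixed $m$-plane. Integrating first along that plane, we find
\begin{equation}\label{eq:schur}
\int_GK(x,x')\Big(\frac{t+t'+|x-x'|}{t}\Big)^{1/4}\frac{dx'}{t'^2}\le C\int_0^\infty\frac{t^{1/4}\rho^{1/2}}{(t+\rho)^{3/4}}\frac{d\rho}{\rho}=:C_0,
\end{equation}
where $C_0$ depends only on $N$.

\begin{lemma}\label{lem:contraction}
For every $\vartheta>0$ there exist $R\ge20$ and $\delta>0$ such that, if $(y,s)$ is $\delta$-cylindrical, then
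\[
e(x)\le\vartheta\int_{G_R(y,s)}K(x,x')\,e(x')\,\frac{dx'}{t(x')^2}\qquad\text{for all }x\in G_{20}(y,s).
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $y=0$, $s=1$, axis $\{z=0\}$, a fixed $h$, $R_n\to\infty$, and $\delta_n\to0$ as fast as we wish. Let $x_n$ be the points where the inequality fails, and $\lambda_n:=e_n(x_n)$. Then $0<\lambda_n\to0$ and
\begin{equation}\label{eq:contra}
\int_{G_{R_n}}K_n(x_n,x')\,e_n(x')\,t_n(x')^{-2}\,dx'\le\lambda_n/\vartheta.
\end{equation}
The potentials $f_n$ converge to $\im z^\nu$ on compact subsets of the cover. Choose models $F_n$ with $|f_n-F_n|\le C\lambda_n$ on $B_{t_n(x_n)/4}(x_n)$.

By \eqref{eq:contra}, every fixed small ball away from the axis contains a point where $e_n=O(\lambda_n)$. Around that point, $f_n$ is within $O(\lambda_n)$ of some model. Using finite chains of overlapping balls and Lemma \ref{lem:manifold}, we obtain $f_n-F_n=O(\lambda_n)$ on each compact subset of the cover. In particular, the constants by which $f_n$ and $F_n$ are multiplied after one turn differ by $O(\lambda_n)$. Changing the parameter $a$ of $F_n$ by $O(\lambda_n)$, we may assume that they are equal.

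Along a subsequence, $(f_n-F_n)/\lambda_n$ therefore converges locally uniformly to a harmonic function $w$ with $w(r,\theta+2\pi,\xi)=(-1)^hw(r,\theta,\xi)$.

Fix a point $x$ off the axis. Suppose that $e_n(x)=O(\lambda_n)$ along a subsequence, and let $\widetilde F_n$ be models that realize $e_n(x)$ up to $o(\lambda_n)$. By Lemma \ref{lem:manifold}, $(\widetilde F_n-F_n)/\lambda_n$ subconverges to an element of $\mathcal T$. It follows that
\[
\liminf_{n\to\infty}e_n(x)/\lambda_n\ge c\,e_w(x).
\]
By \eqref{eq:contra} and Fatou's lemma, $w$ satisfies the hypothesis of Lemma \ref{lem:liouville}, so $w\in\mathcal T$. Hence there are models of the form $F_n+\lambda_nw+o(\lambda_n)$. They give $e_n(x_n)=o(\lambda_n)$, a contradiction.
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{prop:carleson}
There exist $\delta,C>0$ with the following property. Let $Q$ be a dyadic cube, and let $(y_a,\rho_a)$ be finitely many pairs with $y_a\in Q$ and $\rho_a\le\ell(Q)$ dyadic. Assume that:
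\begin{itemize}
\item $(y_a,s)$ is $\delta$-cylindrical for every dyadic $s\in[\rho_a,\ell(Q)]$;
\item pairs with the same radius $\rho$ have their centers in distinct dyadic cubes of side $\rho$.
\end{itemize}
Then
\begin{equation}\label{eq:carleson}
\sum_a\rho_a^m\,E(y_a,\rho_a)\le C\,\ell(Q)^m.
\end{equation}
If all the $\rho_a$ are equal, then also
\begin{equation}\label{eq:packing}
\sum_a\rho_a^m\le C\,\ell(Q)^m.
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\ell(Q)=1$. By (C2), all the pairs have the same order. Pairs with $\rho_a>1/8$ are boundedly many, so we discard them.

\textbf{Step 1. The neck region.} Let
\[
d(x):=\min_a\big(\rho_a+\tfrac1{10}|x-y_a|\big).
\]
This function is positive and $\frac1{10}$-Lipschitz. If $d(x)<1$, let $y_x$ be the center of the first minimizing pair, and let $s_x$ be dyadic with $s_x\le d(x)<2s_x$. Then $(y_x,s_x)$ is $\delta$-cylindrical and $|x-y_x|<20s_x$. Put
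\[
p(x):=\dist(x,P(y_x,s_x)).
\]
By (C2), on $B_{3d(x)}(x)\cap\{d<1\}$ the function $p$ agrees with $\dist(\cdot,P(y_x,s_x))$ up to $o(1)d$. If $p(x)>d(x)/2$, then $x\in G_{20}(y_x,s_x)$ and $t(x)=p(x)+o(1)d(x)$. Define
\begin{gather*}
W:=\{d<1,\ p>d/2,\ t>d\},\qquad W_0:=W\cap\{t<2d,\ d<1/2\},\\
W_c:=\{d<1/4,\ p\le1.1\,d\},\qquad I:=\int_We\,t^{-2},\qquad J:=\int_{W_0}d^{-2}.
\end{gather*}
Both integrals are finite.

Given $x\in W_c$, move away from $P(y_x,s_x)$ along a normal until the distance is $1.5\,d(x)$. The ball of radius $d(x)/100$ around the resulting point lies in $W_0\cap B_{3d(x)}(x)$. Since $d$ is comparable to $d(x)$ on $B_{3d(x)}(x)$, Fubini's theorem gives
\begin{equation}\label{eq:core}
\int_{W_c}d^{-2}\le CJ.
\end{equation}

\textbf{Step 2. We have $J\le C(1+I)$.} On $\{d<1\}$, let $\chi_1:=\min\{1,t/d-1\}$ in $W$ and $\chi_1:=0$ elsewhere. By Step 1, $\chi_1$ vanishes near every point where $p\le0.7d$, so it is locally Lipschitz. Let $\chi_2:=\min\{1,(2-2d)^+\}$. The divergence theorem, applied to $\chi_1\chi_2\nabla\log t$, gives
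\[
\int\chi_2\nabla\chi_1\cdot\nabla\log t=-\int\chi_1\nabla\chi_2\cdot\nabla\log t-\int\chi_1\chi_2\,\Delta\log t.
\]
The first term on the right is supported where $1/2\le d\le1$ and $t>1/2$, so it is at most $C$. The second is at most $CI$ by \eqref{eq:defect}. Almost everywhere on $W\cap\{t<2d\}$,
\[
\nabla\chi_1\cdot\nabla\log t\ge\frac{|\nabla t|^2}{td}-\frac{|\nabla t|}{10d^2}\ge\frac1{3d^2},
\]
and $\nabla\chi_1=0$ almost everywhere else. This proves the claim.

\textbf{Step 3. We have $I\le o(1)(1+J)$.} Apply Lemma \ref{lem:contraction} with $\vartheta=1/(2C_0)$, and put
\[
W^+:=\bigcup_{x\in W}G_R(y_x,s_x).
\]
Fix $x'\in W^+$. All points $x\in W$ with $x'\in G_R(y_x,s_x)$ have $s_x$ comparable to $t(x')$ and lie within a comparable distance of $x'$, with constants depending on $R$. By (C2) and \eqref{eq:tbasic}, at $x'$ and at all these points $t$ is within a factor $2$ of the distance to a single plane. Integrate the inequality of Lemma \ref{lem:contraction} against $t^{-2}dx$ over $W$. By \eqref{eq:schur} and the symmetry of $K$, we get $I\le\frac12\int_{W^+}e\,t^{-2}$. Hence
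\[
I\le\int_{W^+\setminus W}e\,t^{-2}.
\]
On the bounded set $W^+$ we have $e=o(1)$ and $t\ge d/(2R^2)$. Moreover, $W^+\setminus W\subset W_c\cup\{d\ge1/4\}$. The claim now follows from \eqref{eq:core}.

\textbf{Step 4. Conclusion.} Steps 2 and 3 give $I+J\le C$ when $\delta$ is small.

Let $x\in S(y_a,\rho_a)$. Then $d(x)\le1.8\rho_a$. All centers are singular, so by (C1) they are at distance at least $(2-o(1))\rho_a$ from $x$. Thus $d(x)\ge\rho_a/6$. By (C2) and \eqref{eq:tbasic}, both $p(x)$ and $t(x)$ are at least $(2-o(1))\rho_a$, and so $x\in W$. Since $t$ is comparable to $\rho_a$ on $S(y_a,\rho_a)$, these shells have bounded overlap. Therefore the left side of \eqref{eq:carleson} is at most $CI$.

If all the radii equal $\rho$, then the balls $B_{\rho/2}(y_a)$ lie in $W_c$, have bounded overlap, and $d\le2\rho$ on them. So \eqref{eq:packing} follows from \eqref{eq:core}.
\end{proof}

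\subsection{Spiral points}

In the next two lemmas $\delta$ is a fixed small number.

\begin{lemma}\label{lem:rigidity}
Let $(A_n,\bu_n)\to(A,\bv)$ on domains exhausting $\R^N$. Assume that, for each $\bu_n$, the pair $(0,1)$ is $\delta$-cylindrical and $H(0,1)=1$, and that $E(0,1)\to0$. Then $\bv$ is a spiral whose axis contains $0$. Along a subsequence, its word is the word of these pairs.
\end{lemma}

\begin{proof}
Passing to a subsequence, the approximating cylinders converge. By Lemma \ref{lem:cleanup}, $0\in\Sigma_{\bv}$, so $(0,1)$ is $\delta$-cylindrical for $\bv$. The potentials converge smoothly near the limiting shell $S$.

The excess tends to $0$ along a sequence of points of the shells. By Lemma \ref{lem:manifold}, the potential of $\bv$ coincides on some ball with a model close to $\im z^\nu$. By analyticity the two coincide on the cover of $S$. Comparing them after one turn shows that the parameter $a$ is the number $\alpha$ in (C1). By the definition of potentials, $\bv$ therefore agrees in $S$ with a spiral $\bm U$.

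Let $\mathcal O$ be an open sector of $\bm U$ in which $U_i>0$. It is connected and meets $S$. The set of points of $\mathcal O$ near which $v_i=U_i$ is open and nonempty. It is also closed in $\mathcal O$, since near a limit point both functions are positive, hence analytic. So $\bv=\bm U$ in every sector, and therefore everywhere. The singular point $0$ must lie on the axis.
\end{proof}

\begin{lemma}\label{lem:spiral}
Suppose that $(y,2^{-i})$ is $\delta$-cylindrical for all $i\ge j$, and that $\sum_{i\ge j}E(y,2^{-i})<\infty$. Then $y$ is a spiral point. If $P_y$ denotes the axis of the blow-ups, then $\Sigma_{\bu}\cap B_r(y)$ lies within distance $o(r)$ of $y+P_y$ as $r\to0$.

Moreover, let $\Pi_i(y)$ be the mean of $D^2(t^2)$ over $S(y,2^{-i})$. Then
\begin{equation}\label{eq:Pi}
|\Pi_i(y)-\Pi(y)|\le C\sum_{l\ge i}E(y,2^{-l}),
\end{equation}
where $\Pi(y)$ is $2(\nu-1)^2/|\nu-1-\ii\alpha|^2$ times the orthogonal projection onto $P_y^\perp$.
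\end{lemma}

\begin{proof}
The indices $\cN_i(y)$, $i\ge j$, are bounded, so the rescalings are precompact by Lemma \ref{lem:compact}. By Lemma \ref{lem:rigidity}, every limit along dyadic scales is a spiral. The other limits are multiples of dilations of these, hence spirals with the same axes. By (C2), they all have the same $h$ and $|\alpha|$.

Consecutive shells overlap in a fixed proportion of their volume. By \eqref{eq:defect} and the Poincar\'e inequality,
\[
|\Pi_i(y)-\Pi_{i+1}(y)|\le C\big(E(y,2^{-i})+E(y,2^{-i-1})\big).
\]
So $\Pi_i(y)$ converges, with the rate \eqref{eq:Pi}. By \eqref{eq:tmodel}, the limit is the stated multiple of the normal projection of any blow-up. Hence the axis is unique. A spiral is singular only on its axis, so the assertion on $\Sigma_{\bu}$ follows from Lemma \ref{lem:cleanup}.
\end{proof}

\section{Measure bounds for the singular set}\label{sec:4}

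In this section we prove Theorem \ref{thm:all}. Let $\bu$ satisfy \eqref{eq:M}. There is $\Lambda_0=\Lambda_0(N,k,M)$ such that, if $\eps(A)$ is small,
\begin{equation}\label{eq:start}
\cN_0(x)\le\Lambda_0\qquad\text{for all }x\in B_1.
\end{equation}
Indeed, otherwise Lemma \ref{lem:compact} would produce a nontrivial element of $\sS_0(B_4)$ with $H(x,1)=0$ for some $x\in\overline{B_1}$, contrary to (S1).

Put $\Lambda:=\Lambda_0+1$ and $h_0:=2\Lambda+3$, and fix $\delta$ as in Section \ref{sec:3}. To shorten the notation, we write $(y,j)$ for the pair $(y,2^{-j})$.

\subsection{Pinched and thin scales}

We call $(y,j)$ \emph{controlled} if $y\in\Sigma_{\bu}\cap B_1$ and $\cN_i(y)\le\Lambda$ for $0\le i\le j$. We call it \emph{$\eta$-pinched} if $j\ge1/\eta$ and the numbers $\cN_i(y)$ with $|i-j|\le1/\eta$ lie in an interval of length $\eta$.

Suppose that $\eps(A_n)\to0$, $j_n\to\infty$, and $(y_n,j_n)$ is controlled for $\bu_n$. By Lemmas \ref{lem:compact} and \ref{lem:cleanup}, the normalized rescalings at $(y_n,j_n)$ subconverge to a nontrivial $\bv\in\sS_0(\R^N)$. This limit is singular at $0$ and grows at most like $|x|^\Lambda$. By (S1), the doubling indices converge at all rescaled points and scales.

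\begin{lemma}\label{lem:split}
Let $0<\delta'\le\delta$ and $\sigma>0$. There exist $\eta,c>0$ and $j_*$, with $c$ independent of $\sigma$, such that the following holds for $j\ge j_*$ and $\eps(A)$ small.
\begin{enumerate}
\item[(1)] Let $Q$ be a cube of generation $j$. The points $y\in Q$ for which $(y,j)$ is controlled, $\eta$-pinched and not $\delta'$-cylindrical lie within distance $\sigma\ell(Q)$ of an affine $(m-1)$-plane.
\item[(2)] If $(y,j)$ is controlled and $\delta$-cylindrical, and $(y,j+1)$ is not $\delta'$-cylindrical, then $E(y,j)\ge c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise there are counterexamples with $\eta_n,\eps(A_n)\to0$ and $j_n\to\infty$. In each of them, choose such points $y_0,\dots,y_m$, each at distance at least $\sigma\ell(Q)$ from the affine span of the previous ones. Rescale at $(y_0,j_n)$. By (S1), the limit $\bv$ is homogeneous about $m+1$ affinely independent points. The degrees agree, since they equal the growth rate at infinity, so $\bv$ is invariant along an $m$-plane. By (S2), it is a cylinder, of order at most $2\Lambda$. Then $(y_0,j_n)$ is $\delta'$-cylindrical for $n$ large, a contradiction.

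(2) Otherwise there are counterexamples with $E(y_n,j_n)\to0$, $\eps(A_n)\to0$ and $j_n\to\infty$. By Lemma \ref{lem:rigidity}, the limit is a cylinder. So $(y_n,j_n+1)$ is $\delta'$-cylindrical for $n$ large, again a contradiction.
\end{proof}

We now choose the constants, in this order.
\begin{itemize}
\item A number $\sigma=2^{-n_0}$, specified in the proof of Proposition \ref{prop:cover}. It depends only on the constants of Proposition \ref{prop:carleson} and of Lemma \ref{lem:split}(2) for $\delta'=\delta$.
\item A number $\eta\le1/4$, given by Lemma \ref{lem:split}(1) for $(\delta,\sigma)$.
\item A number $\delta_*\le\delta$ such that $\dist(\cN_j(y),\frac12\mathbb Z)\le\eta/100$ whenever $(y,j)$ is $\delta_*$-cylindrical.
\item An index $j_0$ beyond which Lemma \ref{lem:split}(1) holds for $(\delta,\sigma)$, and Lemma \ref{lem:split}(2) holds for both $\delta$ and $\delta_*$.
\item An arbitrarily small dyadic number $\sigma'$, and then $\eta'\le\eta/100$ and $j_1\ge j_0$ given by Lemma \ref{lem:split}(1) for $(\delta_*,\sigma')$.
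\end{itemize}
Finally, $\eps(A)$ is taken small in terms of all of these. In the rest of the section, the constants $C$ do not depend on $\sigma'$.

We call $(y,j)$ \emph{thin} if $j\ge j_1$ and it is controlled, $\eta'$-pinched and not $\delta_*$-cylindrical. The doubling index can increase appreciably only by passing through a thin scale.

\begin{lemma}\label{lem:climb}
If $(y,i)$ is controlled and not thin for $j\le i<j'$, then $\cN_{j'}(y)\le\cN_j(y)+\eta/2$.
\end{lemma}

\begin{proof}
Suppose not. One of the two numbers $\cN_j+\eta/4$ and $\cN_j+\eta/2$ is at distance at least $\eta/8$ from $\frac12\mathbb Z$. Call it $\lambda$, and let $p\in(j,j']$ be the first index with $\cN_p\ge\lambda$.

Fix an integer $T\ge j_1+1/\eta'$, and apply Lemma \ref{lem:doubling}(1) with $2T$ and $\eta'/2$. It shows that $p>j+2T$, and that $|\cN_i-\lambda|\le\eta'/2$ for $p-2T\le i\le p$. So $(y,p-T)$ is $\eta'$-pinched. By the choice of $\lambda$, it is not $\delta_*$-cylindrical. Hence it is thin, a contradiction.
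\end{proof}

Let $\tau(y,j)\in[j,\infty]$ be the first index $i\ge j$ for which $(y,i)$ is thin. We call $(y,j)$ \emph{admissible} if $(y,i)$ is controlled for every integer $i\in[j,\tau(y,j)]$. We record three facts.
\begin{itemize}
\item Points of $X$ are admissible at every index.
\item If $(y,j)$ is admissible and $\tau(y,j)=\infty$, then $y\in X$.
\item Every $y\in\Sigma_{\bu}\cap B_1$ is admissible at $j_0$. This follows by induction from \eqref{eq:start} and Lemma \ref{lem:climb}, since $\tau(y,0)\ge j_1\ge j_0$.
\end{itemize}

If $(y,j)$ is admissible, then at most $b_0=b_0(\Lambda,\eta)$ indices in $[j,\tau(y,j))$ fail to be $\eta$-pinched. To see this, consider such an index $i$ whose window $[i-1/\eta,i+1/\eta]$ lies in $[j,\tau(y,j)]$. By Lemma \ref{lem:climb}, $\cN$ drops by more than $\eta$ between two indices of the window. By the same lemma, its running minimum from $j$ then drops by more than $\eta/2$. Since $0\le\cN\le\Lambda$, there are at most $2\Lambda/\eta$ disjoint windows of this kind.

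\subsection{The covering argument}

For a cube $Q$ of generation $j\ge j_0$, let
\[
Y(Q):=\{y\in X\cap Q:\ (y,i)\text{ is $\delta$-cylindrical for all }i\ge j\}.
\]
By \eqref{eq:packing},
\begin{equation}\label{eq:YQ}
\cH^m(Y(Q))\le C\ell(Q)^m.
\end{equation}
For an outer measure $\Phi$, put $\|\Phi\|:=\sup\Phi(Q)/\ell(Q)^m$, the supremum being over cubes of generation at least $j_0$.

\begin{proposition}\label{prop:cover}
Let $\|\Phi\|<\infty$, and assume that $\Phi(Y(Q))\le a_0\,\ell(Q)^m$ for all such cubes. Then, for every cube $Q$ of generation $j\ge j_0$,
\[
\Phi\big(\{y\in Q:\ (y,j)\text{ is admissible}\}\big)\le C\big(a_0+\sigma'\|\Phi\|\big)\ell(Q)^m.
\]
\end{proposition}

\begin{proof}
Let $a:=a_0+\sigma'\|\Phi\|$. By Lemma \ref{lem:split}(1), the points of $Q$ that are thin at $j$ are covered by $C(\sigma')^{1-m}$ cubes of side $\sigma'\ell(Q)$. Thus
\begin{equation}\label{eq:thin}
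\Phi\big(\{y\in Q:\ (y,j)\text{ is thin}\}\big)\le Ca\,\ell(Q)^m.
\end{equation}

Let $\mathcal E_j(b)$ be the set of points $y$ that are admissible at $j$ and have at most $b$ indices in $[j,\tau(y,j))$ that are not $\eta$-pinched. If $y\in\mathcal E_j(b)$ and $j\le i\le\tau(y,j)$, then $y\in\mathcal E_i(b)$. Define
\[
\mathsf M(b):=\sup_Q\frac{\Phi(\mathcal E_j(b)\cap Q)}{\ell(Q)^m},\qquad \mathsf M(-1):=0,
\]
where $j\ge j_0$ is the generation of $Q$. Define $\mathsf M'(b)$ in the same way, using only the points that are not $\delta$-cylindrical at $j$. These numbers are finite.

\textbf{Step 1.} We claim that, with $C_1$ depending only on $N$,
\begin{equation}\label{eq:step1}
\mathsf M'(b)\le4\,\mathsf M(b-1)+C_1\sigma\,\mathsf M(b)+Ca.
\end{equation}
Consider the points of $\mathcal E_j(b)\cap Q$ that are not $\delta$-cylindrical at $j$. Those with $\tau(y,j)<j+n_0$ contribute at most $Ca$, by \eqref{eq:thin} applied to subcubes. Among the others, those that are not $\eta$-pinched at $j$ belong to $\mathcal E_{j+1}(b-1)$. They contribute at most $2^{N-m}\mathsf M(b-1)$. The remaining ones belong to $\mathcal E_{j+n_0}(b)$. By Lemma \ref{lem:split}(1), they are covered by $C_1\sigma^{1-m}$ cubes of side $\sigma\ell(Q)$. This proves \eqref{eq:step1}.

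\textbf{Step 2.} We claim that, with $C_2$ independent of $\sigma$,
\begin{equation}\label{eq:step2}
\mathsf M(b)\le C_2\,\mathsf M'(b)+Ca.
\end{equation}
In view of \eqref{eq:thin}, it suffices to consider points $y\in\mathcal E_j(b)\cap Q$ that are $\delta$-cylindrical and not thin at $j$. Let $p(y)>j$ be the first index that is thin or not $\delta$-cylindrical. Points with $p(y)=\infty$ lie in $Y(Q)$ and contribute at most $a$.

Consider next the points for which $(y,p(y))$ is not $\delta$-cylindrical. By Lemma \ref{lem:split}(2), $E(y,p(y)-1)\ge c(\delta)$. For each $i$, choose one such point with $p(y)-1=i$ in every cube of generation $i$ that contains one. Applying \eqref{eq:carleson} to finite subfamilies, we see that these cubes $Q'$ satisfy
\[
\sum\ell(Q')^m\le\frac{C}{c(\delta)}\,\ell(Q)^m.
\]
In each child of $Q'$, the points in question belong to $\mathcal E_{i+1}(b)$ and are not $\delta$-cylindrical at $i+1$. So they contribute at most a multiple of $\mathsf M'(b)$ that is independent of $\sigma$.

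Finally, consider the points for which $(y,p(y))$ is thin. This pair is not $\delta_*$-cylindrical, so the same argument applies with $c(\delta_*)$ in place of $c(\delta)$. By \eqref{eq:thin}, these points contribute at most $Ca$. This proves \eqref{eq:step2}.

\textbf{Step 3.} Choose $\sigma$ with $C_1C_2\sigma\le1/2$. Then \eqref{eq:step1} and \eqref{eq:step2} give $\mathsf M(b)\le C\,\mathsf M(b-1)+Ca$. Hence $\mathsf M(b_0)\le Ca$, which is the assertion.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm:all}]
We apply Proposition \ref{prop:cover} three times, with $\sigma'$ small. Note that boundedly many cubes of generation $j_0$ cover $B_1$.

First, take $\Phi=\cH^m_\varrho(\,\cdot\cap X)$, where $\cH^m_\varrho$ is the Hausdorff premeasure at scale $\varrho>0$. Then $\|\Phi\|<\infty$, and we may take $a_0=C$ by \eqref{eq:YQ}. Since points of $X$ are always admissible, $\|\Phi\|\le C+C\sigma'\|\Phi\|$. So $\|\Phi\|\le C$, and letting $\varrho\to0$ gives $\cH^m(X)\le C$.

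Second, let $X'$ be the union of all the sets $Y(Q)$, and take $\Phi=\cH^m_\infty(\,\cdot\cap(X\setminus X'))$. Now $a_0=0$, so $\|\Phi\|\le C\sigma'\|\Phi\|$. Hence $\cH^m(X\setminus X')=0$.

Third, take $\Phi=\cH^m_\infty(\,\cdot\cap Z)$. Then $\|\Phi\|\le C$ and $a_0=0$. Since all points of $Z$ are admissible at $j_0$, we get $\cH^m_\infty(Z)\le C\sigma'$. This proves (2), on choosing $\sigma'$ in terms of $\kappa$.

It remains to study one set $Y(Q)$. For a dyadic cube $Q'\subset Q$ that meets it, let $E(Q')$ be the supremum of $E(y,\ell(Q'))$ over $y\in Y(Q)\cap Q'$. By \eqref{eq:YQ} for $Q'$, and by \eqref{eq:carleson},
\[
\sum_{Q'}E(Q')\,\cH^m(Y(Q)\cap Q')\le C\sum_{Q'}E(Q')\,\ell(Q')^m<\infty.
\]
So $\cH^m$-almost every $y\in Y(Q)$ satisfies the hypotheses of Lemma \ref{lem:spiral}. Such a point is a spiral point, and $\Sigma_{\bu}$ has a tangent $m$-plane there. A set with such a tangent plane at each of its points is countably $m$-rectifiable \cite[Lemma 15.13]{Ma}. This proves (1).
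\end{proof}

\section{The three-dimensional case}\label{sec:5}

By Lemma \ref{lem:doubling}(2), the doubling index cannot cross a level outside $\mathcal F_N$. We show that in dimension three almost every level has this property.

\begin{proposition}\label{prop:sard}
The set $\mathcal F_3$ has Lebesgue measure zero.
\end{proposition}

\begin{proof}
Let $\bv\in\sS_0(\R^3)$ be nontrivial and homogeneous of degree $\nu>0$, and put $\lambda:=\nu(\nu+1)$.

\textbf{Step 1. The set $\Sigma_{\bv}\cap\mathbb S^2$ is finite.} Suppose that distinct singular points $p_n\in\mathbb S^2$ converge to $p$. Blow up at $p$ with radii $|p_n-p|$. The limit is homogeneous, singular at $0$ and invariant in the direction $p$. By (S2), it is a cylinder with axis $\R p$. By Lemma \ref{lem:cleanup}, it is also singular at a unit vector orthogonal to $p$, which is impossible.

Let $\bm p=(p_1,\dots,p_n)$ list these points. The potentials $v_i$ and $v_i-v_j$ agree up to sign on overlaps. They therefore define a section $\psi$ of a flat real line bundle over $\mathbb S^2\setminus\bm p$ with holonomy in $\{\pm1\}$, and $-\Delta_{\mathbb S^2}\psi=\lambda\psi$. By (S1), $\psi$ and $\nabla\psi$ are bounded.

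\textbf{Step 2. The number $\lambda$ is a critical value of one of countably many functionals.} Fix a configuration $\bm p^0$ of distinct points and such a bundle over its complement. Let $\mathcal V$ be the $H^1$ closure of the compactly supported smooth sections. It embeds compactly in $L^2$, by Rellich's theorem away from $\bm p^0$ and the Sobolev inequality for $|\phi|$.

For $\bm p$ in a neighborhood $\mathcal O$ of $\bm p^0$, choose diffeomorphisms $\Psi_{\bm p}$ of $\mathbb S^2$, smooth jointly in all variables, with $\Psi_{\bm p^0}=\mathrm{id}$ and $\Psi_{\bm p}(p_l^0)=p_l$. Let $g$ be the round metric, let $g_{\bm p}:=\Psi_{\bm p}^*g$, and define
\[
\mathcal Q(\bm p,\phi):=\frac{\int|\nabla\phi|^2_{g_{\bm p}}\,dv_{g_{\bm p}}}{\int\phi^2\,dv_{g_{\bm p}}},\qquad \bm p\in\mathcal O,\quad \phi\in\mathcal V\setminus\{0\}.
\]
This functional is smooth. A bundle is determined by its signs at the punctures, so countably many such families cover all configurations and all bundles.

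Choose a family containing the configuration and the bundle of Step 1. Then $\Psi_{\bm p}^*\psi\in\mathcal V$, since points have zero capacity. We claim that $(\bm p,\Psi_{\bm p}^*\psi)$ is a critical point of $\mathcal Q$, with value $\lambda$. The derivative in $\phi$ vanishes by the eigenvalue equation. Each derivative in $\bm p$ is a multiple of $\int_{\mathbb S^2}\langle\mathbb T,\nabla V\rangle$, where $V$ is a smooth vector field and
\[
\mathbb T:=2\,d\psi\otimes d\psi-(|\nabla\psi|^2-\lambda\psi^2)\,g.
\]
The tensor $\mathbb T$ is bounded, and it is divergence free away from the punctures. Removing small discs around the punctures and integrating by parts, we see that the integral vanishes.

\textbf{Step 3. The critical values of $\mathcal Q$ form a null set.} Since $\mathcal Q$ is $0$-homogeneous in $\phi$, we may restrict $\phi$ to the Hilbert manifold $\{\|\phi\|_{L^2}=1\}$. At a critical point, the Hessian of $\mathcal Q$ is a coercive form plus a compact one, because $\mathcal O$ is finite dimensional. So it is Fredholm. By the Lyapunov--Schmidt reduction, the values of $\mathcal Q$ at nearby critical points are critical values of a $C^\infty$ function of finitely many variables. They form a null set by the Morse--Sard theorem. Countably many such neighborhoods cover the critical set, and the proposition follows.
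\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3d}]
Choose $\Lambda_1\in(\Lambda_0,\Lambda)\setminus\mathcal F_3$. By \eqref{eq:start} and Lemma \ref{lem:doubling}(2), if $\eps(A)$ is small, then $\cN_j(x)\le\Lambda_1$ for all $x\in B_1$ and $j\ge0$. Since $H(x,\cdot)$ is nondecreasing, this gives (1). It also shows that $Z=\emptyset$, so (2) and (3) follow from Theorem \ref{thm:all}.
\end{proof}

The same proof works in any dimension in which $\mathcal F_N$ contains no half-line, after enlarging $\Lambda_0$.

\begin{proof}[Proof of Corollary \ref{cor:dirichlet}]
Let $\Phi_i$ be the harmonic extension of $\varphi_i$. By comparison,
\[
\Phi_i-e\sum_{j\ne i}\Phi_j\le\widehat u_i\le u_i\le\Phi_i,
\]
since $q_{ij}\le e=\exp(1)$. The left side is positive near any boundary point where $\varphi_i>0$. So $\bu$ is bounded, and $|\bu|\ge c$ at a fixed interior point, uniformly in $A$.

Cover $K$ by finitely many balls $B_r(x)$ with $B_{4r}(x)\Subset\Omega$. If $\eps(A)$ is small, then $\sup_{B_r(x)}|\bu|\ge c$ for each of them. Otherwise Lemma \ref{lem:compact} would give a nontrivial element of $\sS_0(\Omega)$ vanishing on a ball, contrary to (S1). Thus \eqref{eq:M} holds in each ball with a fixed $M$, and Theorem \ref{thm:3d} applies.
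\end{proof}

\section{Spiral filaments}\label{sec:6}

We finally return to arbitrary $N\ge3$.

\begin{proof}[Proof of Theorem \ref{thm:filament}]
Take $\gamma$ from (S3), and put $h_0:=3$ and $\Lambda:=\frac32+2\gamma$. By (S3), $\Lambda\notin\mathcal F_N$. Let $R$ be given by Lemma \ref{lem:contraction} for a small $\vartheta=\vartheta(N)$ fixed in Step 3. Let $\delta$ be small in terms of $R$.

\textbf{Step 1. All nearby singular points are cylindrical at all small scales.} By the hypothesis, $\cN_j(x_0)<\Lambda$ for some large $j$. By continuity, $\cN_j(x)<\Lambda$ for all $x$ near $x_0$. By Lemma \ref{lem:doubling}(2), $\cN_i(x)\le\Lambda$ for these $x$ and all $i\ge j$.

We claim that, if $\eps(A)$ is small and $i-j$ is large, both in terms of $N,k,\delta$ only, then $(y,2^{-i})$ is $\delta$-cylindrical for every singular point $y$ among them. Otherwise, compactness gives a nontrivial $\bv\in\sS_0(\R^N)$ that is singular at $0$, has doubling index at most $\Lambda$ at all dyadic scales, and is not a cylinder of order $3$. Its blow-ups and blow-downs at $0$ are homogeneous and singular, so they have degree $3/2$ by (S3). By (S1), $\bv$ is itself $3/2$-homogeneous. This contradicts (S3).

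After a translation and a dyadic rescaling, we may therefore assume that $x_0=0$, and that $(y,s)$ is $\delta$-cylindrical for all $y\in\Sigma_{\bu}\cap B_2$ and all dyadic $s\le1$. By (C2), all these pairs have the same three-letter word.

\textbf{Step 2. There are no holes.} Let $(y,s)$ be such a pair, and let $p\in P(y,s)\cap B_{2s}(y)$. Consider the disc of radius $s$ centered at $p$ and normal to $P(y,s)$. By (C1), continuation along its boundary multiplies a potential by a negative number. So the disc contains a singular point. By (C1) again, that point is within $o(1)s$ of $p$.

Given $x\in B_1\setminus\Sigma_{\bu}$, let $y$ be a nearest singular point, and let $s$ be dyadic with $s\le|x-y|<2s$. By what we just proved, $\dist(x,P(y,s))\ge|x-y|-o(1)s$. Hence
\[
x\in G_{20}(y,s),\qquad t(x)=(1+o(1))\dist(x,\Sigma_{\bu}),\qquad e(x)\le1.
\]
In particular, by Lemma \ref{lem:cleanup}, only the three components of the word are nontrivial in $B_1$.

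\textbf{Step 3. The excess decays.} Fix $y_1\in\Sigma_{\bu}\cap B_{1/2}$ and $\varrho>0$, and put
\[
\varpi(x):=(\varrho+|x-y_1|)^{1/4},\qquad \mathsf M:=\sup_{B_1\setminus\Sigma_{\bu}}e/\varpi<\infty.
\]
If $|x-y_1|\ge1/(4R)$, then $e(x)/\varpi(x)\le(4R)^{1/4}$. Otherwise, with $(y,s)$ as in Step 2, we have $G_R(y,s)\subset B_1\setminus\Sigma_{\bu}$. Since $t(x)\le2|x-y_1|$,
\[
\frac{\varpi(x')}{\varpi(x)}\le\Big(\frac{t(x)+t(x')+|x-x'|}{t(x)/2}\Big)^{1/4}\qquad\text{for }x'\in G_R(y,s).
\]
Lemma \ref{lem:contraction} and \eqref{eq:schur} then give $e(x)/\varpi(x)\le2C_0\vartheta\,\mathsf M$. With $\vartheta:=1/(4C_0)$, we conclude that $\mathsf M\le(4R)^{1/4}$. Letting $\varrho\to0$, we obtain
\[
E(y_1,s)\le Cs^{1/4}\qquad\text{for all small dyadic }s.
\]

\textbf{Step 4. Conclusion.} By Lemma \ref{lem:spiral}, every $y\in\Sigma_{\bu}\cap B_{1/2}$ is a spiral point with three arms, and $|\Pi_i(y)-\Pi(y)|\le C2^{-i/4}$. The vanishing order is given by \eqref{eq:alpha} and \eqref{eq:order}.

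If $2^{-i-1}<|y_1-y_2|\le2^{-i}$, the shells $S(y_1,2^{-i})$ and $S(y_2,2^{-i})$ overlap in a fixed proportion of their volume. By \eqref{eq:defect} and the Poincar\'e inequality, $|\Pi_i(y_1)-\Pi_i(y_2)|\le C2^{-i/4}$. Hence $y\mapsto P_y$ is H\"older continuous with exponent $1/4$.

By (C1), $\Pi_i(y)$ is $o(1)$-close to twice the projection normal to $P(y,2^{-i})$. So, for $y$ near $0$ and $s$ small, all the planes $P(y,s)$ make a small angle with $P_0$. By (C1), the same is true of all chords of $\Sigma_{\bu}$ near $0$. Thus $\Sigma_{\bu}$ is, near $0$, a Lipschitz graph over a subset of $P_0$.

The argument of Step 2, applied to discs normal to $P_0$, shows that this subset is a neighborhood of $0$. By Lemma \ref{lem:spiral}, the graph has the tangent plane $P_y$ at each of its points $y$. It is therefore of class $C^{1,1/4}$.
\end{proof}

\end{document}
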